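# The optimal oracle complexity of finite-sum saddle-point problems with nonbilinear coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yazdandoost Hamedani and Jalilzadeh showed that a convex–concave saddle-point problem with $n$ smooth components can be solved with $O(\sqrt n/\varepsilon)$ component gradients. For Euclidean norms and mean-square smooth components, we determine the complexity up to a universal constant, as a function of $n$, $\varepsilon$, both diameters and all three block Lipschitz constants. Our upper bound has no logarithmic factors and, for weak coupling, improves the best previous bounds by a factor of up to $n^{1/4}$. The matching lower bound holds for all randomized algorithms. It is new even for $n=1$, where it shows that nonbilinear coupling is strictly harder than bilinear coupling.

## 1. Problem and results

Let $X,Y$ be compact convex subsets of Euclidean spaces, with diameters at most $D_x,D_y$, and let $Z=X\times Y$. We consider

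$$\min_{x\in X}\max_{y\in Y}\ \mathcal L(x,y)=f(x)+\Phi(x,y)-h(y),\qquad \Phi=\frac1n\sum_{i=1}^n\Phi_i .$$

Here $f,h$ are known continuous convex functions and $\Phi$ is convex–concave. The components are continuously differentiable and need not be convex–concave. For $z=(x,y)$ and $z'=(x',y')$ in $Z$, we assume

$$
\begin{aligned}
\Big(\frac1n\sum_i|\nabla_x\Phi_i(z)-\nabla_x\Phi_i(z')|^2\Big)^{1/2}&\le L_{xx}|x-x'|+L_{xy}|y-y'|,\\
\Big(\frac1n\sum_i|\nabla_y\Phi_i(z)-\nabla_y\Phi_i(z')|^2\Big)^{1/2}&\le L_{xy}|x-x'|+L_{yy}|y-y'|.
\end{aligned}\tag{1}
$$

This is weaker than the componentwise assumption of [1], with $L_{xy}$ the larger of the two cross constants used there.

A *query* $(i,z)$ with $z\in Z$ returns $\Phi_i(z)$ and $\nabla\Phi_i(z)$. Put

$$G(z;u)=\mathcal L(x,u_y)-\mathcal L(u_x,y),\qquad \operatorname{Gap}(z)=\max_{u\in Z}G(z;u).$$

As in [1], the goal is to output $z\in Z$ with $\mathbb E\operatorname{Gap}(z)\le\varepsilon$. The scale-invariant parameters are

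$$A=\frac{L_{xx}D_x^2}{\varepsilon},\qquad B=\frac{L_{yy}D_y^2}{\varepsilon},\qquad C=\frac{L_{xy}D_xD_y}{\varepsilon}.$$

### Previous results

The table translates earlier results into these parameters, allowing each upper bound the benefit of regularization and of rescaling the two blocks.

| Work | Number of queries |
|---|---|
| Yazdandoost Hamedani–Jalilzadeh [1]; Alacaoglu–Malitsky [2] | $O\big(n+\sqrt n(A+B+C)\big)$ |
| Luo–Xie–Zhang–Zhang [3] | $\widetilde O\big(n+n^{3/4}(\sqrt A+\sqrt B)+\sqrt n\,C+\sqrt{nAB}\big)$ |
| Wang–Li [4], using full gradients | $\widetilde O\big(n\,[1+\sqrt A+\sqrt B+C+(AB)^{1/4}\sqrt C]\big)$ |
| Lower bounds from bilinear instances, for restricted classes of algorithms [5, 6, 7] | $\Omega\big(n+n^{3/4}(\sqrt A+\sqrt B)+\sqrt n\,C\big)$ |

For $n=1$, the last row is attained when the coupling is bilinear [8, 9]. Whether it is attainable for general coupling was left open by [4, 6].

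The sharper bounds of [8, 10] require a given decomposition into separable terms and a coupling term, with a separate oracle for each. The diagonal constants of the coupling term still enter them linearly. Recent work gives optimal bounds for finite-sum inclusions with a single Lipschitz constant [11], and for communication between the two players [12].

### Main theorem

Define

$$\boxed{\ \mathcal Q=n+n^{3/4}(\sqrt A+\sqrt B)+\sqrt n\,C+\min\Big\{\sqrt{nAB},\ n^{3/4}(AB)^{1/4}\sqrt C\Big\}.\ }$$

**Theorem.** Let $n\ge1$. The following hold with universal constants.

**(a)** For all $A,B,C\ge0$, a randomized algorithm achieves $\mathbb E\operatorname{Gap}\le\varepsilon$ with $O(\mathcal Q)$ expected queries. Besides queries, it uses only vector operations, projections onto $X,Y$, and proximal maps of $f,h$ over $X,Y$.

**(b)** For all $A,B,C>0$, every randomized algorithm that achieves $\mathbb E\operatorname{Gap}\le\varepsilon$ on all instances satisfying (1) makes $\Omega(\mathcal Q)$ expected queries on some instance. This holds even if $f=h=0$ and $X,Y$ are balls of sufficiently large dimension.

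Part (a) is never worse than any upper bound in the table, and it can be polynomially better than all of them. If $A=B=nC$ and $C\ge1$, the earlier bounds are all of order at least $n^{3/2}C$, whereas $\mathcal Q=\Theta(n^{5/4}C)$.

For $n=1$, the theorem gives

$$\Theta\big(1+\sqrt A+\sqrt B+C+(AB)^{1/4}\sqrt C\big).$$

So the extra term in the Wang–Li bound is necessary, and the open question above has a negative answer.

**Scope.** We treat Euclidean norms only, whereas [1, 2] also allow Bregman distances. Part (a) applies under the componentwise assumption of [1]. For $n>1$, part (b) concerns the mean-square class (1), and we do not claim it for the smaller componentwise class.

**Normalization.** After rescaling $x$, $y$ and $\mathcal L$, we assume $D_x=D_y=\varepsilon=1$. Then $(L_{xx},L_{yy},L_{xy})=(A,B,C)$. Write $\alpha=A/\sqrt n$, $\beta=B/\sqrt n$ and $H=\sqrt{\alpha\beta}$, so that

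$$\mathcal Q/n=1+\sqrt\alpha+\sqrt\beta+C/\sqrt n+\sqrt{H\min\{H,C\}}.\tag{2}$$

## 2. The upper bound

The function $G$ is convex in its first argument and concave in its second, and $G(z;u)=-G(u;z)$. For weights $p,q>0$, let

$$\langle z,z'\rangle=p\,x\cdot x'+q\,y\cdot y',\qquad \|z\|^2=\langle z,z\rangle.$$

We use a stochastic form of the relative-error proximal step of [13].

**Definition.** A *$(p,q)$-step at $c\in Z$* is a randomized procedure returning $\bar z\in Z$ and a vector $g$. We require that there be a random vector $\zeta$ and a random scalar $e$, not necessarily computable, such that

$$G(\bar z;u)\le\langle g+\zeta,\bar z-u\rangle+e\qquad\text{for all }u\in Z,\tag{3}$$

$$\mathbb E\zeta=0,\qquad \mathbb E\big[e+\|\zeta\|^2+\|g+\bar z-c\|^2\big]\le\tfrac18\mathbb E\|\bar z-c\|^2.\tag{4}$$

Taking $u=\bar z$ shows that $e\ge0$. Every call uses fresh randomness. We give two implementations of a step and one way to accelerate steps.

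### 2.1 A variance-reduced step

The first implementation uses the centered gradient estimator of [1, 14].

**Lemma 1.** If $A\le\sqrt n\,p$, $B\le\sqrt n\,q$ and $C\le\sqrt{npq}$, then a $(p,q)$-step costs $O(n)$ queries.

*Proof.* Translate so that $c=0$. Put

$$F_i=(p^{-1}\nabla_x\Phi_i,\,-q^{-1}\nabla_y\Phi_i),\qquad F=\tfrac1n\textstyle\sum_iF_i,\qquad \psi(z)=f(x)+h(y).$$

By (1), $\frac1n\sum_i\|F_i(z)-F_i(z')\|^2\le L^2\|z-z'\|^2$ with $L=2\sqrt n$. In particular, $F$ is $L$-Lipschitz.

Set $\delta=1/64$, $m=L^2/\delta^2$ and $\rho=\delta m=L^2/\delta$. Start at $z_0=0$. For $0\le t<m$, draw $i_t$ uniformly and compute

$$\widehat F_t=F(0)+F_{i_t}(z_t)-F_{i_t}(0),$$

$$z_{t+1}=\arg\min_{z\in Z}\Big\{\langle\widehat F_t,z\rangle+\psi(z)+\tfrac12\|z\|^2+\tfrac\rho2\|z-z_t\|^2\Big\}.$$

Return

$$\bar z=\frac1m\sum_{t=1}^m z_t,\qquad g=-\bar z-\delta z_m+\frac{F(z_m)-F(0)}m.$$

This takes $O(n)$ queries.

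The error $\nu_t=F(z_t)-\widehat F_t$ has conditional mean zero and conditional second moment at most $L^2\|z_t\|^2$. Put $d_t=z_{t+1}-z_t$ and

$$w_t=-z_{t+1}-\rho d_t+F(z_{t+1})-F(z_t)+\nu_t.$$

Convexity–concavity and the optimality condition for $z_{t+1}$ give

$$G(z_{t+1};u)\le\langle F(z_{t+1}),z_{t+1}-u\rangle+\psi(z_{t+1})-\psi(u)\le\langle w_t,z_{t+1}-u\rangle .$$

Averaging proves (3) with

$$\zeta=\frac1m\sum_t\nu_t,\qquad e=\frac1m\sum_t\langle w_t,z_{t+1}\rangle-\langle g+\zeta,\bar z\rangle.$$

Let $M=\frac1m\sum_{t=1}^m\mathbb E\|z_t\|^2$, $E=\mathbb E\|z_m\|^2$ and $R=\mathbb E\|\bar z\|^2\le M$. Then

$$\mathbb E\zeta=0,\qquad \mathbb E\|\zeta\|^2\le\delta^2M,\qquad \mathbb E\|g+\bar z\|^2\le4\delta^2E.$$

Apply Young's inequality to $\langle F(z_{t+1})-F(z_t),z_{t+1}\rangle$ and to $\langle\nu_t,d_t\rangle$, each time spending $\frac\rho4\|d_t\|^2$. This gives

$$\langle w_t,z_{t+1}\rangle\le-(1-\delta)\|z_{t+1}\|^2+\tfrac\rho2\big(\|z_t\|^2-\|z_{t+1}\|^2\big)+\langle\nu_t,z_t\rangle+\|\nu_t\|^2/\rho.$$

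The expected average of the right side is at most $-(1-2\delta)M-\delta E/2$. Also,

$$-\mathbb E\langle g+\zeta,\bar z\rangle\le R+2\delta\sqrt{EM}+\delta M\le R+\delta E/4+5\delta M.$$

Therefore

$$\mathbb E\big[e+\|\zeta\|^2+\|g+\bar z\|^2\big]\le R-(1-8\delta)M-(\delta/4-4\delta^2)E\le R/8.\qquad\blacksquare$$

### 2.2 Acceleration without logarithmic loss

The next scheme is based on the accelerated proximal point method [15]. Other accelerations without logarithmic loss appear in [16, 17].

**Lemma 2.** Suppose $\mathcal L(x,\cdot)$ is $\mu$-strongly concave for every $x$, and put $P(x)=\max_y\mathcal L(x,y)$. Let $N\ge48q/\mu$ and $K\ge1$ be integers. From any $(x_0,y_0)\in Z$, using $NK$ $(p,q)$-steps, one can compute $(x_K,\bar y)\in Z$ such that

$$P(x_K)-\mathcal L(x,\bar y)\le\frac{4\big(p|x-x_0|^2+q\operatorname{diam}(Y)^2\big)}{NK^2}+\Xi\qquad\text{for all }x\in X.$$

Here $\Xi$ does not depend on $x$, and $\mathbb E\Xi\le0$. If $Y$ is a single point, then $\mu$ is arbitrary and $N=1$ is allowed.

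*Proof.* Apply (3) at $(u+\bar z)/2$. Strong concavity and $G(\bar z;\bar z)=0$ give

$$G(\bar z;u)+\tfrac\mu4|\bar z_y-u_y|^2\le\langle g+\zeta,\bar z-u\rangle+2e.\tag{5}$$

*Inner loop.* Given $c\in Z$, set $c_1=c$. For $j=1,\dots,N$, take a step at $c_j$ and set $c_{j+1}=\Pi_Z(c_j-g_j)$, where $\Pi$ denotes projection. Return $\tilde z=\frac1N\sum_j\bar z_j$ and $c^+=c_{N+1}$.

Expanding squares and using nonexpansiveness of $\Pi_Z$ gives

$$\langle g_j,\bar z_j-u\rangle\le\tfrac12\|u-c_j\|^2-\tfrac12\|u-c_{j+1}\|^2+\tfrac12\|g_j+\bar z_j-c_j\|^2-\tfrac12\|\bar z_j-c_j\|^2.$$

Also $\langle\zeta_j,\bar z_j-c_j\rangle\le\|\zeta_j\|^2+\frac14\|\bar z_j-c_j\|^2$. Summing (5) and using convexity, we obtain for all $u\in Z$

$$N\big[G(\tilde z;u)+\tfrac\mu4|\tilde z_y-u_y|^2\big]\le\tfrac12\|u-c\|^2-\tfrac12\|u-c^+\|^2+\langle S,c-u\rangle+\xi,\tag{6}$$

where $S=\sum_j\zeta_j$ and

$$\xi=\sum_j\Big[\langle\zeta_j,c_j-c\rangle+2e_j+\|\zeta_j\|^2+\tfrac12\|g_j+\bar z_j-c_j\|^2-\tfrac14\|\bar z_j-c_j\|^2\Big].$$

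The $\zeta_j$ are martingale differences, so (4) gives

$$\mathbb ES=0,\qquad \mathbb E\big[\xi+\tfrac12\|S\|^2\big]\le0.\tag{7}$$

*Outer loop.* Let $W_0=0$, and define $a_k>0$ by $a_k^2=W_k=W_{k-1}+a_k$. Then $a_1=1$ and $a_k\ge(k+1)/2$. In particular, $W_k\le3W_{k-1}$ for $k\ge2$.

Set $v_0=x_0$. For $k=1,\dots,K$, run the inner loop at

$$c=\big((1-a_k^{-1})x_{k-1}+a_k^{-1}v_{k-1},\ y_{k-1}\big),$$

and set

$$(x_k,y_k)=\tilde z,\qquad v_k=\Pi_X\big(v_{k-1}+a_k(c_x^+-c_x)\big).$$

Write $S_k=(S_k^x,S_k^y)$ and $\xi_k$ for the error terms of this run. Finally, let $\bar y=\sum_ka_ky_k/W_K$.

For the analysis, let $\hat y_k$ maximize $\mathcal L(x_k,\cdot)$, and put $s_k=|y_k-\hat y_k|^2$ and $s_k'=|y_k-\hat y_{k-1}|^2$. Since (6) holds for all $u$ simultaneously, we may take

$$u=\big((1-a_k^{-1})x_{k-1}+a_k^{-1}x,\ \hat y_k\big).$$

Convexity and strong concavity give

$$W_k\mathcal L(u_x,y_k)\le W_{k-1}\big(P(x_{k-1})-\tfrac\mu2s_k'\big)+a_k\mathcal L(x,y_k).$$

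Moreover, $a_k(u_x-c_x)=x-v_{k-1}$ and $a_k|u_x-c_x^+|\ge|x-v_k|$. Multiply (6) by $W_k$, use $N\mu\ge48q$, and apply Young's inequality to the term containing $S_k^y$:

$$
\begin{aligned}
&N\big[W_kP(x_k)-W_{k-1}P(x_{k-1})-a_k\mathcal L(x,y_k)\big]+12qW_ks_k+24qW_{k-1}s_k'\\
&\quad\le\tfrac p2\big(|x-v_{k-1}|^2-|x-v_k|^2\big)+pa_kS_k^x\cdot(v_{k-1}-x)\\
&\qquad+qW_k|\hat y_k-y_{k-1}|^2+W_k\big(\xi_k+\tfrac q2|S_k^y|^2\big).
\end{aligned}
$$

For $k\ge2$,

$$W_k|\hat y_k-y_{k-1}|^2\le3W_ks_k+9W_{k-1}(s_k'+s_{k-1}).$$

After summing over $k$, these terms are absorbed by the left side. The term with $k=1$ contributes at most $q\operatorname{diam}(Y)^2$. We also have

$$\Big(\sum_ka_kS_k^x\Big)\cdot(x_0-x)\le\tfrac12|x-x_0|^2+\tfrac12\Big|\sum_ka_kS_k^x\Big|^2.$$

Using concavity in $y$, we conclude that

$$NW_K\big[P(x_K)-\mathcal L(x,\bar y)\big]\le p|x-x_0|^2+q\operatorname{diam}(Y)^2+\Xi',$$

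where

$$\Xi'=p\sum_ka_kS_k^x\cdot(v_{k-1}-x_0)+\tfrac p2\Big|\sum_ka_kS_k^x\Big|^2+\sum_kW_k\big(\xi_k+\tfrac q2|S_k^y|^2\big).$$

Applying (7) conditionally on the past and using $a_k^2=W_k$, we get

$$\mathbb E\Xi'=\sum_kW_k\,\mathbb E\big[\xi_k+\tfrac12\|S_k\|^2\big]\le0.$$

Since $W_K\ge K^2/4$, the lemma follows. ∎

**Corollary 3.** If $p,q\ge1$, then $O(\sqrt{pq})$ $(p,q)$-steps suffice to achieve $\mathbb E\operatorname{Gap}\le1$. The steps are taken after adding a quadratic to $f$ or $h$.

*Proof.* By exchanging the players, assume $p\ge q$. Add $\frac14|y-y_0|^2$ to $h$. This changes gaps by at most $1/4$ and gives $\mu=1/2$. Apply Lemma 2 with $N=\lceil96q\rceil$ and $K=\lceil\sqrt{p/q}\rceil$. The expected gap of the modified problem is at most $8p/(NK^2)\le1/12$, and $NK\le194\sqrt{pq}$. ∎

### 2.3 A decoupled step

The second implementation freezes the other player's variable, as in [4, 12]. We combine this with the multilevel estimator of a minimizer from [18].

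**Lemma 4.** If $\sqrt{pq}\ge64C$, then a $(p,q)$-step has expected cost

$$O\big(n\,[1+\sqrt{\alpha/p}+\sqrt{\beta/q}]\big).\tag{8}$$

*Proof.* Set $\delta=2^{-12}$. For $w\in Z$, let

$$\varphi_w(z)=G(z;w)+\tfrac12\|z-c\|^2.$$

This function is $1$-strongly convex in $\|\cdot\|$. Denote its minimizer over $Z$ by $z_w^*$.

*A solver.* We claim that from any $z\in Z$, at cost (8), one can compute $z'\in Z$ with

$$\tfrac12\mathbb E\|z'-z_w^*\|^2\le\mathbb E\varphi_w(z')-\varphi_w(z_w^*)\le\tfrac\delta2\|z-z_w^*\|^2.\tag{9}$$

Indeed, $\varphi_w$ is a function of $x$ plus a function of $y$. Regard the first as a saddle problem whose dual space is $\{0\}$, absorbing the quadratic into $f$. Lemma 1 implements its steps with primal weight $p+\alpha$. Apply Lemma 2 with $N=1$ and $K=\lceil\sqrt{8(p+\alpha)/(\delta p)}\rceil$, and do the same for $y$. This proves the second inequality in (9). The first is strong convexity.

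*The step.* Obtain $\bar z$ by applying the solver to $\varphi_c$, starting at $c$.

Let $z^{(0)}=\bar z$, and let $z^{(j)}$ be the result of applying the solver to $\varphi_{\bar z}$, starting at $z^{(j-1)}$. Draw an independent $J\ge1$ with $\Pr(J=j)=2^{-j}$, and compute this sequence only up to index $J$. Set

$$\hat z=\bar z+2^J\big(z^{(J)}-z^{(J-1)}\big),\qquad g=c-\hat z.$$

The expected number of solver calls is three.

*Verification.* Put $z^\circ=z_{\bar z}^*$, $r=\|\bar z-z^\circ\|$ and $R=\mathbb E\|\bar z-c\|^2$. Define

$$E_1=\varphi_c(\bar z)-\varphi_c(z_c^*),\qquad E_2=\varphi_{\bar z}(\bar z)-\varphi_{\bar z}(z^\circ)\ge r^2/2.$$

Since $\|c-z_c^*\|^2\le2\|c-\bar z\|^2+4E_1$, inequality (9) gives $\mathbb EE_1\le2\delta R$.

By (1), the function $\varphi_{\bar z}-\varphi_c$ is Lipschitz in $\|\cdot\|$ with constant

$$\frac{C}{\sqrt{pq}}\|\bar z-c\|\le\sqrt\delta\,\|\bar z-c\|.$$

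Hence

$$E_2\le E_1+\sqrt\delta\,\|\bar z-c\|\,r\le E_1+\delta\|\bar z-c\|^2+E_2/2,$$

and so $\mathbb EE_2\le6\delta R$.

Optimality of $z^\circ$ says that $G(u;\bar z)\ge G(z^\circ;\bar z)+\langle c-z^\circ,u-z^\circ\rangle$ for all $u\in Z$. By antisymmetry, this is (3) with

$$\zeta=\hat z-z^\circ,\qquad e=-G(z^\circ;\bar z)+\langle c-z^\circ,z^\circ-\bar z\rangle=E_2-r^2/2.$$

Condition on $\bar z$. By (9), $\mathbb E\|z^{(j)}-z^\circ\|^2\le\delta^jr^2$. Telescoping gives $\mathbb E\hat z=z^\circ$, and

$$\mathbb E\|\zeta\|^2\le\mathbb E\|\hat z-\bar z\|^2\le\sum_{j\ge1}2^j\cdot4\delta^{j-1}r^2\le16r^2.$$

Now remove the conditioning and note that $g+\bar z-c=\bar z-\hat z$. The left side of the inequality in (4) is at most

$$\mathbb E[e+32r^2]\le64\,\mathbb EE_2\le384\delta R\le R/8.\qquad\blacksquare$$

### 2.4 Proof of Theorem (a)

**Case $C\ge H$.** Take $p=t(1+\alpha)$ and $q=t(1+\beta)$, where

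$$t=\max\Big\{1,\ C\big/\sqrt{n(1+\alpha)(1+\beta)}\Big\}.$$

Lemma 1 applies. By Corollary 3, the cost is

$$O(n\sqrt{pq})=O\big(n\,[1+\sqrt\alpha+\sqrt\beta+H+C/\sqrt n]\big)=O(\mathcal Q).$$

**Case $C<H$.** By symmetry, assume $\alpha\ge\beta>0$. Take

$$s=\max\{1,64C\},\qquad q=\max\{1,s\sqrt{\beta/\alpha}\},\qquad p=s^2/q.$$

Then $1\le q\le s\le p$. Lemma 4 and Corollary 3 give the cost $O\big(n[s+\sqrt{\alpha q}+\sqrt{\beta p}]\big)$. We have

$$\alpha q\le\alpha+sH,\qquad \beta p\le sH,\qquad sH\le\alpha+64CH,\qquad C\le\sqrt{CH}.$$

So the cost is $O\big(n[1+\sqrt\alpha+\sqrt{CH}]\big)=O(\mathcal Q)$. ∎

## 3. The lower bound

For $z=(x,y)\in\mathbb R^T\times\mathbb R^T$, call $(x_t,y_t)$ *level $t$*. Let $P_t$ set all levels above $t$ to zero, with $P_0=0$.

A function has *block bounds* $(A',B',C')$ if it satisfies (1) globally, as a single component, with $(L_{xx},L_{yy},L_{xy})=(A',B',C')$.

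A *chain* is a convex–concave function $\Psi$ on $\mathbb R^T\times\mathbb R^T$ with Lipschitz gradient, $\Psi(0)=0$, and the following two properties.

- **(C1)** For $1\le t\le T$, if $z=P_{t-1}z$, then $\nabla\Psi(z)=P_t\nabla\Psi(z)$.
- **(C2)** There is $u$ with $|u_x|,|u_y|\le\frac12$ such that $\Psi(x,u_y)-\Psi(u_x,y)\ge4$ whenever $x_T=y_T=0$.

Its *increments* are $\Delta_t=\Psi\circ P_t-\Psi\circ P_{t-1}$. We call $\Delta_t$ *local* if it depends only on levels $t-1$ and $t$.

### 3.1 A long chain with weak coupling

The following construction is the main new ingredient. It couples levels at distance $k$ from each other, yet the gradient reveals only one level at a time.

**Lemma 5.** There is a universal constant $\kappa$ with the following property. For all integers $m\ge1$, $k\ge2$ and all $\lambda>0$, there is a chain with $T=mk+1$ and block bounds

$$\kappa m\,(\lambda k^2,\ k^2/\lambda,\ 1).$$

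At least $m(k-1)$ of its increments are local and have block bounds $\kappa m\,(\lambda k^2,\ k^2/\lambda,\ 0)$.

*Proof.* **The link.** For real $a,b,c,d$, put $r=(a-b)-(c-d)$ and define

$$
\begin{aligned}
\Lambda(a,b;c,d)={}&ad-bc+\tfrac52(a-b)^2-\tfrac52(c-d)^2\\
&+(r-b)_+^2-(-r-d)_+^2-\tfrac32r|r|.
\end{aligned}
$$

Its gradient is Lipschitz and vanishes at the origin. Also $\Lambda(c,d;a,b)=-\Lambda(a,b;c,d)$. We need three further facts.

First, $\Lambda$ is convex in $(a,b)$. The term $(r-b)_+^2$ is convex. The other nonaffine terms form a $C^1$ function of $a-b$ whose second derivative is at least $5-2-3=0$ away from its breakpoints. By antisymmetry, $\Lambda$ is concave in $(c,d)$.

Second, for $\theta\ge0$ we have $(-r-\theta)_+^2\le r^2$. Therefore

$$\Lambda(a,b;\theta,\theta)\ge\theta(a-b),\qquad \Lambda(\theta,\theta;c,d)\le-\theta(c-d).\tag{10}$$

Third, let $b=d=0$, so that $r=a-c$. Writing $r_-=(-r)_+$, we have

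$$
\begin{aligned}
\partial_b\Lambda&=-c-5a-4r_+-2r_-+3|r|=-6a,\\
\partial_d\Lambda&=a+5c+2r_++4r_--3|r|=6c.
\end{aligned}\tag{11}
$$

Each derivative in (11) involves only one player's variable. It can therefore be cancelled without adding any coupling.

**The path.** For $\xi=(\xi_0,\dots,\xi_k)$, let $\tilde\xi$ be obtained by dividing the two end entries by $\sqrt k$. Define

$$\Gamma(\xi)=3k^2\sum_{l=1}^k(\tilde\xi_{l-1}-\tilde\xi_l)^2-3(\xi_0-\xi_k)^2.$$

By Cauchy–Schwarz, the sum is at least $(\xi_0-\xi_k)^2/k^2$. Thus $\Gamma$ is a nonnegative quadratic form, and hence convex. It vanishes when $\tilde\xi$ is constant, and its Hessian has norm $O(k^2)$. Moreover,

$$\partial_{\xi_k}\Gamma=6\xi_0\qquad\text{when }\xi_{k-1}=\xi_k=0.\tag{12}$$

**The chain.** Call the levels $t_j=1+jk$, for $0\le j\le m$, *nodes*. Write $x^{[j]}=(x_{t_{j-1}},\dots,x_{t_j})$, and likewise $y^{[j]}$. Put $\theta_x=\sqrt{2\lambda}$ and $\theta_y=\sqrt{2/\lambda}$, so that $\theta_x\theta_y=2$. Define

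$$\Psi_0(x,y)=\theta_xy_1-\theta_yx_1+\sum_{j=1}^m\Big[\Lambda(x_{t_{j-1}},x_{t_j};y_{t_{j-1}},y_{t_j})+\Gamma(x^{[j]})-\Gamma(y^{[j]})\Big].$$

This function is convex–concave. Each level occurs in at most two brackets, so its block bounds are $(O(k^2),O(k^2),O(1))$.

To check (C1), suppose that all levels from $t$ onward vanish, and let $t'>t$.

- If $t'$ is not a node, the derivatives at level $t'$ are linear in levels $t'-1,t',t'+1$. So they vanish.
- If $t'=t_j$, then bracket $j+1$, if present, is evaluated at the origin and has zero gradient. In bracket $j$, the contributions (11) and (12) cancel.

Let $v\in\mathbb R^T$ equal $1$ at nodes and $1/\sqrt k$ elsewhere. Then $|v|^2\le3m$ and $\Gamma(v^{[j]})=0$. By (10), $\Gamma\ge0$ and telescoping,

$$\Psi_0(x,\theta_yv)\ge2-\theta_yx_T,\qquad \Psi_0(\theta_xv,y)\le-2+\theta_xy_T.$$

Therefore

$$\Psi(x,y)=\Psi_0(4\sqrt m\,\theta_xx,\ 4\sqrt m\,\theta_yy)$$

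is a chain, with $u_x=u_y=v/(4\sqrt m)$ in (C2). It has the stated block bounds.

Finally, let $t$ be one of the $m(k-1)$ levels that are not nodes. The increment of $\Psi_0$ at $t$ is

$$6k^2(x_t^2-\sigma x_{t-1}x_t)-6k^2(y_t^2-\sigma y_{t-1}y_t),$$

with $\sigma\in\{1,k^{-1/2}\}$. It is local and has no term mixing $x$ and $y$. Rescaling gives the last claim. ∎

### 3.2 From chains to randomized lower bounds

We use random rotations, as in [19], and smooth gates, as in [20]. Our gates vary slowly on a logarithmic scale. This preserves convexity–concavity and the separate block bounds, up to an arbitrarily small correction.

**Lemma 6.** Let $A,B,C>0$, and let $\Psi$ be a chain with block bounds $(A,B,C)/4$. Let $\mathcal T$ be a nonempty set of levels whose increments are local and have block bounds $(A,B,C)/(4\sqrt n)$. Then every algorithm as in Theorem (b) makes at least $n|\mathcal T|/160$ expected queries on some instance.

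*Proof.* All functions below have locally Lipschitz gradients. So convexity and Lipschitz bounds can be checked on their almost-everywhere Hessians. In this proof, constants in $O(\cdot)$ may depend on $\Psi,T,n$, but not on the parameters $\eta,\tau\in(0,1)$.

**Step 1: gates.** Fix a smooth nondecreasing function $\vartheta$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Set $\chi_1=1$ and $\chi_{T+1}=0$. For $2\le t\le T$, define

$$R_t(z)=\sum_{s\ge t-1}\big[(|x_s|-\tau)_+^2+(|y_s|-\tau)_+^2\big],\qquad \chi_t=\vartheta\Big(\eta\log\frac{R_t}{2T\tau^2}\Big),$$

with $\chi_t=0$ where $R_t=0$. Then $1=\chi_1\ge\chi_2\ge\dots\ge\chi_{T+1}=0$.

For $t\ge2$, property (C1) shows that $\Delta_t$ and $\nabla\Delta_t$ vanish on the range of $P_{t-2}$. With $r_t=|z-P_{t-2}z|$, we therefore have

$$|\Delta_t|=O(r_t^2),\qquad |\nabla\Delta_t|=O(r_t),\qquad r_t^2\le2R_t+4T\tau^2.$$

The derivatives of $\chi_t$ vanish unless $R_t\ge2T\tau^2$. In that region $r_t^2\le4R_t$. Since $|\nabla R_t|=2\sqrt{R_t}$ and $\|\nabla^2R_t\|_{\rm op}\le2$, we also have

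$$|\nabla\chi_t|=O(\eta/\sqrt{R_t}),\qquad \|\nabla^2\chi_t\|_{\rm op}=O(\eta/R_t).$$

The product rule now gives

$$\nabla^2(\chi_t\Delta_t)=\chi_t\nabla^2\Delta_t+O(\eta).\tag{13}$$

Let $\bar\Psi=\sum_t\chi_t\Delta_t$. By (13) and summation by parts,

$$\nabla^2\bar\Psi=\sum_{t=1}^T(\chi_t-\chi_{t+1})\nabla^2(\Psi\circ P_t)+O(\eta).\tag{14}$$

The sum is a convex combination of Hessians of convex–concave functions with block bounds $(A,B,C)/4$.

If $\chi_t<1$, then $r_t^2\le8T\tau^2e^{1/\eta}$. Hence, for fixed $\eta$, $\bar\Psi\to\Psi$ uniformly as $\tau\to0$.

**Step 2: the instance.** For $t\in\mathcal T$, draw independent uniform indices $I_t\in\{1,\dots,n\}$ and put $w_{it}=n\mathbf 1\{i=I_t\}$. For other $t$, put $w_{it}=1$. Define

$$\Psi_i=\sum_tw_{it}\chi_t\Delta_t.$$

The average of the $\Psi_i$ is $\bar\Psi$.

For $t\in\mathcal T$, let $M_t$ be the $xx$ block of $\chi_t\nabla^2\Delta_t$. It is supported on rows and columns $t-1,t$, and its norm is at most $A/(4\sqrt n)$. Bounding a variance by a second moment gives, for every vector $v$,

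$$\frac1n\sum_i\Big|\sum_{t\in\mathcal T}(w_{it}-1)M_tv\Big|^2\le\frac2n\sum_i\sum_{t\in\mathcal T}w_{it}^2|M_tv|^2=2n\sum_{t\in\mathcal T}|M_tv|^2\le\frac{A^2}4|v|^2.$$

The same calculation applies to the other three blocks. Together with (13) and (14), it shows that $(\Psi_i)$ satisfies (1) with constants $\frac34(A,B,C)+O(\eta)$, for every choice of the $I_t$.

Let $U,V$ be independent uniformly random $d\times T$ matrices with orthonormal columns. Let $X=Y$ be the ball of radius $1/2$ about the origin in $\mathbb R^d$. Take $f=h=0$ and

$$\Phi_i(x,y)=\Psi_i(U^\top x,V^\top y)+\tfrac\nu2(|x|^2-|y|^2).$$

By (14), some $\nu=O(\eta)$ makes the average convex–concave.

Choose $\eta$ small, and then $\tau$ small. Then (1) holds with constants $(A,B,C)$. By (C2), uniform convergence and continuity, comparison with the point $(Uu_x,Vu_y)$ also gives

$$|(U^\top x)_T|<\tau\ \text{ and }\ |(V^\top y)_T|<\tau\quad\Longrightarrow\quad\operatorname{Gap}(x,y)\ge3.\tag{15}$$

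**Step 3: a simulated oracle.** Suppose the algorithm makes fewer than $n|\mathcal T|/160$ expected queries on every instance. Let $M=\lfloor n|\mathcal T|/16\rfloor$. If it attempts more than $M$ queries, stop it and output $0$. By Markov's inequality, this happens with probability at most $1/10$.

Fix the algorithm's random seed, and run the truncated algorithm against the following oracle. The oracle keeps a counter $\ell$, initially $0$. On a query with index $i$, it first increases $\ell$ by one if $\ell<T$ and $w_{i,\ell+1}\ne0$. It then answers as if $\Psi_i$ were replaced by $\Psi_i\circ P_\ell$. This answer uses only the first $\ell$ columns of $U,V$ and the indices $I_t$ with $t\le\ell$.

Call a query or output $(x,y)$ *good* if all entries of $(U^\top x,V^\top y)$ at levels above $\ell$ have absolute value less than $\tau$. Here $\ell$ is the counter before any update.

Near a good query, no gate depends on levels above $\ell$, and $\chi_t=0$ for $t\ge\ell+2$. The term $t=\ell+1$ is present in $\Psi_i$ only if the counter increases. Hence the simulated and true answers agree at every good query.

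In the simulation, fix the $I_t$. The event that a given query is made with counter $\ell$ is determined by the first $\ell$ columns of $U,V$. On that event, so is the query point. The same holds for the output. Given those columns, each later column is uniform on the unit sphere of a subspace of dimension at least $d-T$. By Chebyshev's inequality and a union bound, some query or the output fails to be good with probability at most

$$\frac{2T(M+1)}{\tau^2(d-T)}.$$

Choose $d$ so that this is at most $1/10$.

Call $t\in\mathcal T$ *fast* if the counter passes from $t-1$ to $t$ within $n/8$ queries of reaching $t-1$. The run up to reaching $t-1$ does not depend on $I_t$. The subsequent answers do not depend on $I_t$ until that index is queried. So $t$ is fast with probability at most $1/8$.

To reach $T$ within $M$ queries, at least half of the levels in $\mathcal T$ must be fast. By Markov's inequality, this has probability at most $1/4$.

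Now average over the seed. With probability at least $1-\frac1{10}-\frac1{10}-\frac14>\frac12$, the original algorithm follows the simulation and returns a good output while $\ell<T$. By (15), its expected gap on the random instance exceeds $3/2$. This contradicts its guarantee. ∎

### 3.3 Proof of Theorem (b)

It suffices to obtain each term of (2) separately. The first four terms come from standard chains, with $\mathcal T=\{1,\dots,T\}$. For these, put $\theta=1/(2\sqrt T)$ and $u_x=u_y=\theta\mathbf 1$. Property (C1) and locality are immediate in each case.

**The term $1$.** Take $T=1$ and $\Psi=-8x_1$. Lemma 6 gives $\Omega(n)$ queries. We may therefore assume below that the term under consideration exceeds a large constant.

**The terms $\sqrt\alpha$ and $\sqrt\beta$.** With the constant $x_0=\theta$, take

$$\Psi=16T^2\Big[\sum_{t=1}^T(x_{t-1}-x_t)^2-\theta^2\Big].$$

If $x_T=0$, the sum is at least $\theta^2/T$, which proves (C2). The function and its increments have block bounds $(O(T^2),0,0)$. So Lemma 6 applies with $T=\Theta(\sqrt\alpha)$. Exchanging the players gives the term $\sqrt\beta$.

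**The term $C/\sqrt n$.** Take

$$\Psi=8T\Big[\theta(y_1-x_1)+\sum_{t=2}^T(x_{t-1}y_t-y_{t-1}x_t)\Big].$$

If $x_T=y_T=0$, then $\Psi(x,u_y)=2$ and $\Psi(u_x,y)=-2$. The function and its increments have block bounds $(0,0,O(T))$. So Lemma 6 applies with $T=\Theta(C/\sqrt n)$.

**The term $\sqrt{H\min\{H,C\}}$.** If $\min\{H,C\}<16\kappa$, this term is $O(\sqrt H)=O(\sqrt\alpha+\sqrt\beta)$ and is already covered. Otherwise apply Lemma 5 with

$$\lambda=\sqrt{A/B},\qquad m=\Big\lfloor\frac{\min\{H,C\}}{16\kappa}\Big\rfloor\ge1,\qquad k=\Big\lfloor\sqrt{\frac H{4\kappa m}}\Big\rfloor\ge2.\tag{16}$$

Then $4\kappa m\le C$ and $4\kappa mk^2\le H$. Since $\lambda H=A/\sqrt n$ and $H/\lambda=B/\sqrt n$, Lemma 6 applies with

$$|\mathcal T|=m(k-1)=\Omega(\sqrt{mH})=\Omega\big(\sqrt{H\min\{H,C\}}\big).$$

This completes the proof of the theorem. ∎

### 3.4 The strongly convex–strongly concave case

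The gap between [4] and [6] was originally stated for strongly convex–strongly concave problems. Lemma 5 settles it in that setting too, up to logarithmic factors.

Let $n=1$ and $16\kappa\le C\le\sqrt{AB}$. Take the chain with parameters (16) and add $\frac12(|x|^2-|y|^2)$. On the whole space, the resulting function has both strong convexity moduli at least $1$ and block bounds $(A+1,B+1,C)$. It still satisfies (C1).

Its gap at the origin is at most $\frac12|\nabla\Psi(0)|^2=64m$. By (C2), its gap exceeds $3$ at every point whose last level is zero.

By (C1), a method that starts at the origin and stays in the spans of the observed partial gradients gains at most one level per query. It therefore needs $\Omega((AB)^{1/4}\sqrt C)$ queries to reduce the gap by a factor of $22m=O(C)$. For $A=B=C^2$ this is $\Omega(C^{3/2})$, whereas the bilinear rate is $\widetilde O(C)$.

This does not conflict with [8, 10], whose methods query the separable and coupling terms separately. Our oracle returns only their sum, in which (11) and (12) cancel.
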